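\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hyp}{\mathbb{H}^{2}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
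\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Sharp spectral gap up to exponential frequencies]{Sharp spectral gap for random Schottky surfaces up to exponential frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Schottky surface whose limit set has dimension $\delta$. We prove that, with high probability, a random cover of $X$ of degree $n$ has no new resonances with $\re s\geq\delta/2+\eps$ and $|\im s|\leq e^{cn}$. We also prove that new resonances accumulate at every point of the line $\re s=\delta/2$, so the threshold $\delta/2$ is optimal unconditionally.
\end{abstract}

\maketitle

\section{Introduction}

How far to the right can the resonances of a typical finite cover of a Schottky surface lie? We answer this question for frequencies that may be exponentially large in the degree of the cover.

We begin with some background, for which we refer to \cite{Borthwick}. A \emph{Schottky surface} is a quotient $X=\Gamma\backslash\Hyp$ of infinite area, where $\Gamma<\mathrm{PSL}(2,\RR)$ is convex cocompact and free of rank $N\geq2$. Let $\delta\in(0,1)$ be the Hausdorff dimension of the limit set of $\Gamma$. The resolvent $(\Delta_X-s(1-s))^{-1}$ continues meromorphically from $\re s>\frac12$ to $\CC$ \cite{MM}, and its poles are the \emph{resonances} of $X$. The rightmost resonance is $\delta$. The \emph{spectral gap} is the largest $\eps$ such that no other resonance has $\re s>\delta-\eps$, and it is positive \cite{Naud}. Jakobson and Naud \cite{JN} conjectured that $\delta/2$ is the infimum of the $\sigma$ for which only finitely many resonances have $\re s>\sigma$. Both inequalities in this conjecture are open.

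We use the random model of Magee and Naud \cite{MN}. A uniformly random homomorphism $\phi_n:\Gamma\to S_n$ defines the cover
\[
X_n=\Gamma\backslash(\Hyp\times\{1,\ldots,n\})
\]
of degree $n$. A resonance of $X_n$ is \emph{new} if its multiplicity for $X_n$ exceeds its multiplicity, possibly zero, for $X$. Calder\'on, Magee and Naud \cite{CMN} proved that a fixed compact subset of $\{\re s>\delta/2\}$ contains no new resonance asymptotically almost surely (a.a.s.), that is, with probability tending to $1$ as $n\to\infty$. They left high frequencies open, and they deduced the optimality of $\delta/2$ only from the Jakobson--Naud conjecture. Our main theorem concerns the first point.

\begin{thm}\label{thm:main}
For every Schottky surface $X$ and every $\eps>0$ there is $c>0$ such that a.a.s.\ $X_n$ has no new resonance in
\[
\{s\in\CC\mid\re s\geq\delta/2+\eps,\ |\im s|\leq e^{cn}\}.
\]
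\end{thm}

In a smaller, but still stretched exponential, range of frequencies we locate the edge of the new resonances from both sides, with a polynomial error. We have not tried to optimize the exponent.

\begin{thm}\label{thm:sharp}
Let $a=10^{-6}$. For every Schottky surface $X$ and all large enough $n$ the following hold.
\begin{enumerate}
\item With probability at least $1-n^{-a}$, $X_n$ has no new resonance with $\re s\geq\delta/2+n^{-a}$ and $|\im s|\leq\exp(n^a)$.
\item Let $\mathcal I\subset[-\exp(n^a),\exp(n^a)]$ be an interval of length at most $n^a$. With probability at least $1-n^{-a}$, every point of $\delta/2+i\mathcal I$ is within $n^{-a}$ of a new resonance of $X_n$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:main} and Theorem \ref{thm:sharp}(2) with $\mathcal I=\{0\}$ have the following immediate consequence.

\begin{cor}
If $T_n\geq1$ and $\log T_n=o(n)$, then the largest real part of a new resonance of $X_n$ with $|\im s|\leq T_n$ converges to $\delta/2$ in probability. Moreover, a.a.s.\ the spectral gap of $X_n$ is at most $\delta/2+n^{-a}$.
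\end{cor}

Behind Theorem \ref{thm:main} is a square root cancellation estimate for words of length proportional to $n$, which may be useful elsewhere. Fix a Schottky basis of $\Gamma$ and let $\Cc$ be the set of nontrivial cyclically reduced words. For $g\in\Cc$ let $\ell(g)$ be its translation length, and let $F_n(g)$ be the number of fixed points of $\phi_n(g)$ minus one.

\begin{thm}\label{thm:cancel}
Let $\sigma\in(\delta/2,1]$. There are $\alpha,C>0$ and events $\Omega_n$ with $\PP(\Omega_n)\to1$ such that the following holds. If $L\leq\alpha n$, and $b:\Cc\to\CC$ is supported on words of length at most $L$ and satisfies $|b(g)|\leq e^{-\sigma\ell(g)}$, then
\[
\EE\Big[\one_{\Omega_n}\Big|\sum_{g\in\Cc}b(g)F_n(g)\Big|^2\Big]\leq Ce^{8L^2/n}.
\]
\end{thm}

The event $\Omega_n$ does not depend on $b$. This is what allows us to treat exponentially many frequencies at once.

\begin{rem}
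One would like to remove the restriction on $\im s$ from Theorem \ref{thm:main}. We do not prove this. It would give the conjectured upper bound of Jakobson and Naud, up to $\eps$, for the new resonances of a single surface. Our proof takes a union bound over frequencies, and there are only $(n!)^N$ homomorphisms $\Gamma\to S_n$, so beyond height $(n!)^N$ the estimates would in effect have to be deterministic. Likewise, Theorem \ref{thm:sharp}(2) does not produce infinitely many resonances on any one surface.
\end{rem}

\subsection{Comparison with random graphs}

The graph analogue of the bound $\delta/2$ is Friedman's theorem on the second eigenvalue of a random regular graph \cite{Friedman}. Bordenave \cite{Bordenave} gave a new proof, Bordenave and Collins \cite{BC} extended it to strong convergence of random permutations, and polynomial error terms were obtained in \cite{HY,CGTH}. The main obstacle to the trace method is the rare appearance of small dense subgraphs, called \emph{tangles}. They dominate the moments of traces of words of length much larger than $\log n$.

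The frequency $\im s$ has no real counterpart for graphs. It plays a role similar to the dimension of the matrix coefficients in strong convergence. For Gaussian matrices this dimension may be $e^{o(n)}$ \cite{CGH}, while for permutations the results of \cite{BC2} allow dimension $n^{\sqrt{\log n}}$.

Lower bounds are delicate because the operators involved are not normal. McKenzie \cite{McKenzie} recently proved an Alon--Boppana bound for non-backtracking matrices, using the Ihara--Bass formula. Bordenave and Zhu \cite{BZ} obtained the sharp lower bound for the directed configuration model from the fluctuations of traces of powers of order up to $o((\log n)^2/\log\log n)$. The proof of Theorem \ref{thm:sharp}(2) rests on the same principle as theirs, with words of polynomial length.

\subsection{Related results}

Magee and Naud \cite{MN} obtained the region $\re s>3\delta/4$ at bounded frequency. They also found a strip, of unspecified width, that is a.a.s.\ free of new resonances at all frequencies. The region $\re s>\delta/2$ at bounded frequency is from \cite{MN2,CMN}. Moy \cite{Moy} proved a bounded frequency gap for Pollicott--Ruelle resonances of random covers of Anosov surfaces. For $L^2$ eigenvalues of random covers of finite area surfaces, the nearly optimal gap is due to Hide and Magee \cite{HM} in the noncompact case, and a polynomial rate in the compact case to Hide, Macera and Thomas \cite{HMT}.

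For a fixed Schottky surface, the known resonance-free strips at high frequency \cite{BD17,BD18,CD,Soares} do not reach $\delta/2$. Neither do the strips in which \cite{JN} finds infinitely many resonances.

\subsection{Outline of the proofs and organization}

A new resonance at height $T$ forces a certain sum of the form $\sum_w c(w)\rho_n^0(w^{-1})$ to be large, where $\rho_n^0$ is the representation of $\Gamma$ on mean zero vectors in $\CC^n$. We work in $1/T$-neighborhoods of the real axis, following \cite{GLZ}, so the losses are only polynomial in $T$. They are absorbed once the words $w$ are much longer than $\log T$. As in \cite{MN}, we estimate a Hilbert--Schmidt norm, and this leads to Theorem \ref{thm:cancel}.

To prove that theorem we write $F_n(g)$ as a sum over closed walks of products of centered matrix entries, as in \cite{Bordenave}. The new point is the way tangles are removed. We first expand the product, and then impose a condition only on the edges that occur at least \emph{twice} in a given monomial. The condition ignores edges used once, so their cancellation is fully preserved and no remainder terms appear. The walks that are left can be counted by multiplying a few matrices of controlled norm. This count also gives the first four moments asymptotically. Hence smoothed sums of traces are rarely small, whereas a zero-free disk around a point of the critical line would make them all small.

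Section \ref{sec:prelim} fixes the setting and Section \ref{sec:det} collects deterministic estimates. In Section \ref{sec:trunc} we define the truncated traces, state the moment estimate (Proposition \ref{prop:moments}) and deduce Theorem \ref{thm:cancel}. The moment estimate is proved in Section \ref{sec:moments}. Section \ref{sec:gap} contains the proofs of Theorems \ref{thm:main} and \ref{thm:sharp}(1), and Section \ref{sec:lower} the proof of Theorem \ref{thm:sharp}(2).

\section{Preliminaries}\label{sec:prelim}

\subsection{Schottky groups}

By \cite{Button}, $\Gamma$ has a basis $\gamma_1,\ldots,\gamma_N$ with the following property. Let $\Ac=\{\gamma_1^{\pm1},\ldots,\gamma_N^{\pm1}\}$ be the set of \emph{letters}. There are open disks $(D_a)_{a\in\Ac}$, centered on $\RR$ and with disjoint closures, such that $a$ maps $\widehat\CC\setminus D_{a^{-1}}$ onto $\overline{D_a}$.

We identify elements of $\Gamma$ with reduced words, write $|w|$ for the word length, and put $\Gamma_m=\{w:|w|=m\}$. We write $u\to v$ if $|uv|=|u|+|v|$. If $b\in\Ac$ and $w\to b$, we set $D_{wb}=wD_b$. For $w\neq1$, the length of the interval $I_w=D_w\cap\RR$ is denoted $\Upsilon_w$.

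\subsection{Random covers and walks}

Let $\rho_n(\gamma)$ be the permutation matrix of $\phi_n(\gamma)$, and let $\rho_n^0$ be the restriction of $\rho_n$ to the space $V_n^0$ of vectors of mean zero. Thus $F_n(g)=\tr\rho_n^0(g)$. Write $[n]=\{1,\ldots,n\}$.

An \emph{arrow} is a triple $\ee=(x,\nu,y)\in[n]\times[N]\times[n]$, with origin $x$, label $\nu$ and terminus $y$. Put $U_\ee=\rho_n(\gamma_\nu)_{xy}\in\{0,1\}$. The \emph{Schreier graph} $G_n$ is the set of arrows with $U_\ee=1$. Two arrows \emph{clash} if they have the same label and share their origin or their terminus. In particular, equal arrows clash. A set $S$ of arrows is \emph{folded} if no two distinct elements of $S$ clash. If $S$ is not folded then $\PP(S\subset G_n)=0$. If $S$ is folded and has $k_\nu$ arrows with label $\nu$, then
\begin{equation}\label{eq:prob}
\PP(S\subset G_n)=\prod_{\nu=1}^N\frac1{(n)_{k_\nu}},\qquad(n)_k=n(n-1)\cdots(n-k+1).
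\end{equation}

A \emph{walk} consists of a reduced word $w=a_1\cdots a_m$, which it \emph{spells}, and vertices $x_0,\ldots,x_m\in[n]$. Its $j$-th \emph{step} uses the arrow $(x_{j-1},\nu,x_j)$ if $a_j=\gamma_\nu$, and the arrow $(x_j,\nu,x_{j-1})$ if $a_j=\gamma_\nu^{-1}$. The walk is \emph{closed}, with \emph{base point} $x_0$, if $x_m=x_0$.

For folded $S$, let $\rho_S(w)_{xy}\in\{0,1\}$ be the number of walks from $x$ to $y$ that spell $w$ and use only arrows of $S$. Then $\rho_S(1)$ is the identity matrix, $\rho_S(uv)=\rho_S(u)\rho_S(v)$ when $u\to v$, and $\rho_{G_n}=\rho_n$.

\subsection{Conventions}

The constants $C$ and those implied by $\ll$, $\asymp$ and $O(\cdot)$ depend only on $\Gamma$ and its Schottky data, unless we say otherwise. The operator norm is $\|\cdot\|$ and the Hilbert--Schmidt norm is $\|\cdot\|_\HS$. On matrices with nonnegative entries, the operator norm is monotone for the entrywise order.

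\subsection{Transfer operators and zeta functions}

The transfer operator $\Lc_s$ twisted by $\rho_n^0$ acts on square integrable holomorphic maps $f:\bigcup_aD_a\to V_n^0$. It is trace class, and its powers are given by
\begin{equation}\label{eq:transfer}
\Lc_s^mf(z)=\sum_{w\in\Gamma_m,\ w\to b}w'(z)^s\rho_n^0(w^{-1})f(wz),\qquad z\in D_b,
\end{equation}
with the principal branch of the power; see \cite[\S2.4]{CMN}. We use three known facts about the entire function $Z_n(s)=\det(1-\Lc_s)$.

\begin{enumerate}
\item[(Z1)] $Z_n$ is the quotient of the Selberg zeta functions of $X_n$ and $X$ \cite[Proposition 4.4]{MN}. Hence, by \cite[Theorem 10.1]{Borthwick}, its zeros in $\re s>0$ are exactly the new resonances there.
\item[(Z2)] For $\re s>\delta$, the logarithm of the Euler product is the absolutely convergent series
\[
\log Z_n(s)=-\sum_{g\in\Cc}\frac{F_n(g)}{|g|}\,\frac{e^{-s\ell(g)}}{1-e^{-\ell(g)}}.
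\]
Here we used that the conjugacy class of $\gamma^j$, for $\gamma\in\Cc$ not a proper power, contains $|\gamma|$ elements of $\Cc$. In particular, new resonances have $\re s\leq\delta$.
\item[(Z3)] $\log|Z_n(s)|\leq Cn(1+|s|)^2$ for all $s\in\CC$. This is the bound of Pohl and Soares \cite{PS} for zeta functions twisted by a unitary representation.
\end{enumerate}

\section{Deterministic estimates}\label{sec:det}

It is convenient to replace $\Upsilon_w$ by the symmetric weight
\[
\omega(1)=1,\qquad\omega(w)=\min\big\{1,(\Upsilon_w\Upsilon_{w^{-1}})^{1/2}\big\}\quad(w\neq1).
\]

\begin{lem}\label{lem:omega}
There is $\theta>0$ such that the following hold.
\begin{enumerate}
\item[(a)] $\omega(w^{-1})=\omega(w)\leq1$, and $\omega(uv)\asymp\omega(u)\omega(v)$ if $u\to v$.
\item[(b)] $e^{-C|w|}\ll\omega(w)\ll e^{-\theta|w|}$.
\item[(c)] If $w\to b$ and $z\in D_b$, then $|w'(z)|\asymp\omega(w)$ and $|\arg w'(z)|\ll|\im z|$.
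\item[(d)] $\sum_{w\in\Gamma_m}\omega(w)^\delta\asymp1$ for all $m$.
\item[(e)] If $g\in\Cc$, then $e^{-\ell(g)}\asymp\omega(g)$ and $\ell(g)\asymp|g|$.
\item[(f)] For $R\geq1$, the sum of $e^{-\delta\ell(g)}$ over the $g\in\Cc$ with $|\ell(g)-R|\leq C$ is $\gg1$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Upsilon_{w^{-1}}\asymp\Upsilon_w$, and $\Upsilon$ satisfies the estimates in (a), (b) and the first half of (c); see \cite[Lemmas 3.1--3.5]{MN} or \cite[Lemma 3.1]{CMN}. Hence $\omega(w)\asymp\Upsilon_w$ and the same estimates hold for $\omega$.

If $w\neq1$ has last letter $a$, then $w'(z)$ is a positive multiple of $(z-x)^{-2}$ with $x=w^{-1}\infty\in\overline{I_{a^{-1}}}$. Since $b\neq a^{-1}$ we have $|\re z-x|\gg1$, which gives the rest of (c).

By \cite[Lemma 2.11]{BD17}, the Patterson--Sullivan probability measure $\mu$ satisfies $\mu(I_w)\asymp\Upsilon_w^\delta$. This gives (d), as the $I_w$ with $w\in\Gamma_m$ partition the limit set.

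If $g\in\Cc$ has first letter $a$, then $g\to a$, so $g$ has its attracting fixed point $x$ in $I_a$. Since $g'(x)=e^{-\ell(g)}$, (e) follows from (b) and (c).

For (f), consider the words $w$ with $\omega(w)<e^{-R}$ that have no proper prefix with this property. They satisfy $\omega(w)\asymp e^{-R}$, and their intervals partition the limit set, so $\sum\omega(w)^\delta\gg1$. Append to each of them a letter other than the inverses of its first and last letters. This gives distinct elements of $\Cc$, and we conclude by (e).
\end{proof}

For $\sigma\in[\delta/2,1]$ and a folded set $S$, define the \emph{Green matrix}
\[
\mathsf G_S=\sum_{w\in\Gamma}\omega(w)^\sigma\rho_S(w),
\]
with entries in $[0,\infty]$. We call $S$ \emph{$(\sigma,K)$-tame} if it is folded and $\|\mathsf G_S\|\leq K$. Tameness can be tested on the finite sets $\Bc_\tau=\{w:\omega(w)\geq\tau\}$, $0<\tau\leq\frac12$. By Lemma \ref{lem:omega}(b) and (d),
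\begin{equation}\label{eq:ball}
\max_{w\in\Bc_\tau}|w|\ll\log(1/\tau),\qquad\#\Bc_\tau\ll\tau^{-\delta}\log(1/\tau).
\end{equation}

\begin{lem}\label{lem:tame}
There is $c_0=c_0(\Gamma)>0$ with the following property. Let $S$ be folded and $\mathsf T_S=\sum_{w\in\Bc_\tau}\rho_S(w)$. If $\|\mathsf T_S\|\leq c_0\tau^{-\sigma}$, then $\|\mathsf G_S\|\leq2\|\mathsf T_S\|$.
\end{lem}

\begin{proof}
As $\|\mathsf T_S\|\geq1$, the hypothesis forces $\tau\leq c_0$. So $\Ac\subset\Bc_\tau$ if $c_0$ is small. Given a word not in $\Bc_\tau$, split off its longest prefix $u$ that lies in $\Bc_\tau$. Then $u\neq1$ and $\omega(u)\ll\tau$.

Iterating, every $w$ is a reduced product $u_1\cdots u_kv$ of elements of $\Bc_\tau$, with $k\geq0$ and $\omega(w)\leq(C\tau)^k$ for some $C\geq1$. Therefore $\mathsf G_S\leq\sum_{k\geq0}(C\tau^\sigma)^k\mathsf T_S^{k+1}$ entrywise, and any $c_0\leq1/(2C)$ small enough works.
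\end{proof}

\begin{lem}\label{lem:logder}
Let $0\leq\re s\leq2$ and $0<\eps<1$. If $Z_n$ has no zero at distance less than $\eps$ from $s$, then $|Z_n'(s)/Z_n(s)|\ll n(1+|s|)^2/\eps$.
\end{lem}

\begin{proof}
Let $s_1=2+i\im s$ and $A=n(1+|s|)^2$. By (Z2) and (Z3), $\log|Z_n(z)/Z_n(s_1)|\leq CA$ for $|z-s_1|\leq8$. By Jensen's formula there are $O(A)$ zeros $z$ with $|z-s_1|\leq4$. By Landau's lemma \cite[\S3.9, Lemma $\alpha$]{Titchmarsh}, $Z_n'(s)/Z_n(s)=\sum_z(s-z)^{-1}+O(A)$, where the sum is over these zeros.
\end{proof}

\section{Truncated traces and the proof of Theorem \ref{thm:cancel}}\label{sec:trunc}

\subsection{The truncation}

We work with parameters $\sigma\in[\delta/2,1]$, $K\geq1$, $\Lambda\geq1$ and an integer $L\geq1$ that satisfy
\begin{equation}\label{eq:param}
\sum_{|w|\leq L}\omega(w)^{2\sigma}\leq\Lambda,\qquad\Xi L\leq\frac n2,\qquad\text{where }\ \Xi=C_1(K\Lambda)^{36}.
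\end{equation}
Here $C_1=C_1(\Gamma)$ is a large constant, fixed in Section \ref{sec:moments}. Tame will mean $(\sigma,K)$-tame. Let $\Omega=\Omega(\sigma,K,L)$ be the event that every subset of $G_n$ with at most $L$ arrows is tame.

Let $\Pi$ be the $n\times n$ matrix with all entries $1/n$. For $g=a_1\cdots a_m\in\Cc$ we have $F_n(g)=\tr\prod_j(\rho_n(a_j)-\Pi)$. Expanding the trace and then the product gives
\begin{equation}\label{eq:expand}
F_n(g)=\sum_P\prod_{j=1}^m\Big(U_{\ee_j}-\frac1n\Big)=\sum_P\sum_{I\subset[m]}\Big(-\frac1n\Big)^{m-|I|}\prod_{j\in I}U_{\ee_j},
\end{equation}
where $P$ runs over the closed walks spelling $g$, and $\ee_j$ is the arrow used by the $j$-th step of $P$. We call the steps in $I$ \emph{real} and the others \emph{virtual}. Let $S(P,I)$ be the set of arrows used by at least two real steps.

The \emph{truncated trace} $\widetilde F_n(g)$ is the last sum in \eqref{eq:expand}, restricted to the pairs $(P,I)$ for which $S(P,I)$ is tame. A nonzero term of \eqref{eq:expand} has $S(P,I)\subset G_n$. Hence
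\begin{equation}\label{eq:agree}
\widetilde F_n(g)=F_n(g)\quad\text{on }\Omega,\text{ whenever }|g|\leq L.
\end{equation}

We call $b:\Cc\to\CC$ \emph{admissible} if it vanishes on words longer than $L$ and $|b(g)|\leq\omega(g)^\sigma$. For such $b$ we put
\[
Y_b=\sum_{g\in\Cc}b(g)\widetilde F_n(g).
\]
The next estimate is the core of the paper. It is proved in Section \ref{sec:moments}.

\begin{prop}\label{prop:moments}
Assume \eqref{eq:param}.
\begin{enumerate}
\item For every admissible $b$ we have $\EE|Y_b|^2\leq2\Xi e^{8L^2/n}$.
\item Assume also that $L^2\leq n$ and $K\geq C_1$. Let $p\leq4$, and let $b_1,\ldots,b_p$ be admissible functions of $|g|$ and $\ell(g)$ alone. Then
\[
\EE\prod_{i=1}^pY_{b_i}=\sum_\pi\prod_{\beta\in\pi}\kappa_\beta+O\big(\Xi^2Ln^{-1/2}\big),
\]
where $\pi$ runs over the partitions of $[p]$ and
\begin{equation}\label{eq:kappa}
\kappa_\beta=\sum_{u\in\Cc}(2|u|)^{|\beta|-1}\sum_{\substack{m_i\geq1\ (i\in\beta)\\ \sum_im_i\geq2}}\ \prod_{i\in\beta}b_i(u^{m_i}).
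\end{equation}
\end{enumerate}
\end{prop}

\subsection{Small subgraphs are tame}

We use two choices of parameters. For the first we need two known results on the regular representation $\lambda$ of $\Gamma$.

\begin{itemize}
\item Bordenave and Collins \cite[Theorem 3]{BC}: $\|\rho_n^0(f)\|\to\|\lambda(f)\|$ in probability, for every $f\in\CC[\Gamma]$.
\item Haagerup \cite{Haagerup}: $\|\lambda(f)\|\leq(m+1)\|f\|_2$ if $f$ is supported on $\Gamma_m$.
\end{itemize}

\begin{prop}\label{prop:linear}
For every $\sigma\in(\delta/2,1]$ there are $K,\Lambda,\alpha>0$ such that \eqref{eq:param} holds for all $L\leq\alpha n$, and $\Omega(\sigma,K,\lfloor\alpha n\rfloor)$ holds a.a.s.
\end{prop}

\begin{proof}
The series $\Lambda=\sum_w\omega(w)^{2\sigma}$ converges by Lemma \ref{lem:omega}(b) and (d). Let $f$ be the indicator function of $\Bc_\tau$. By \eqref{eq:ball} and Haagerup's inequality, $\|\lambda(f)\|\ll\tau^{-\delta/2}\log^3(1/\tau)$. Fix $\tau$ so small that $\|\lambda(f)\|+3\leq c_0\tau^{-\sigma}$. Put $K=2c_0\tau^{-\sigma}$, and take $\alpha$ with $2\alpha\,\#\Bc_\tau\leq1$ and $2\alpha\Xi\leq1$.

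A.a.s.\ we have $\|\rho_n^0(f)\|\leq\|\lambda(f)\|+1$. Suppose this holds, let $S\subset G_n$ have at most $\alpha n$ arrows, and let $\mathsf P$ be the coordinate projection onto the at most $2\alpha n$ endpoints of these arrows. Then $\mathsf T_S\leq\mathrm{Id}+\mathsf P\rho_n(f)\mathsf P$ entrywise. Since $\rho_n(f)=\rho_n(f)(\mathrm{Id}-\Pi)+\#\Bc_\tau\,\Pi$ and $\|\mathsf P\Pi\mathsf P\|\leq2\alpha$, we get $\|\mathsf T_S\|\leq\|\lambda(f)\|+3$. So $S$ is tame by Lemma \ref{lem:tame}.
\end{proof}

The second choice of parameters is
\begin{equation}\label{eq:poly}
\sigma=\delta/2,\qquad L=\lfloor n^{1/1000}\rfloor,\qquad K=L^2,\qquad\Lambda=CL.
\end{equation}
Here $\Xi\ll L^{108}$, so \eqref{eq:param} holds for large $n$ by Lemma \ref{lem:omega}(d). The error term in Proposition \ref{prop:moments}(2) is then $O(n^{-1/4})$.

\begin{prop}\label{prop:poly}
With the parameters \eqref{eq:poly} we have $\PP(\Omega)=1-O(n^{-1/6})$.
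\end{prop}

\begin{proof}
We use the usual exploration argument, as in \cite{Bordenave}. Let $\tau=n^{-1/(5\delta)}$. The prefixes of words of $\Bc_\tau$ lie in $\Bc_{\tau/C}$, so their number $q$ is $O(n^{1/5}\log n)$.

Fix $x\in[n]$ and reveal, one arrow at a time, the walks in $G_n$ that start at $x$ and spell these prefixes. At most $q$ arrows are revealed. Given the past, each new arrow leads to an already visited vertex with probability at most $q/(n-q)$. The probability that this happens twice for some $x$ is at most $nq^4/(n-q)^2\ll n^{-1/6}$.

Outside this event, each of the revealed graphs is connected and has at most one cycle. In such a graph, two vertices are joined by at most three non-backtracking walks of a given length: one turning each way around the cycle, and one using no edge of it. By \eqref{eq:ball}, all entries of $\sum_{w\in\Bc_\tau}\rho_n(w)$ are then $O(\log n)$. If $S\subset G_n$ has at most $L$ arrows, it follows that $\|\mathsf T_S\|\ll L\log n$. For large $n$ this is less than both $L^2/2$ and $c_0\tau^{-\delta/2}=c_0n^{1/10}$, so Lemma \ref{lem:tame} applies.
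\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cancel}]
Take $K,\Lambda,\alpha$ from Proposition \ref{prop:linear} and let $\Omega_n=\Omega(\sigma,K,\lfloor\alpha n\rfloor)$. For $L\leq\alpha n$ this event is contained in $\Omega(\sigma,K,L)$. By Lemma \ref{lem:omega}(e), $b/C$ is admissible. The theorem now follows from \eqref{eq:agree} and Proposition \ref{prop:moments}(1).
\end{proof}

\section{Moments of the truncated traces}\label{sec:moments}

In this section we prove Proposition \ref{prop:moments}. Fix $p\leq4$ and admissible $b_1,\ldots,b_p$, and put
\[
M=pL,\qquad\eta=3\sqrt{M/n}.
\]
If $C_1$ is large enough, then \eqref{eq:param} implies $M\leq n/4$ and $\eta\leq1/(4N)$.

\subsection{Configurations and their weights}

Let $P_1,\ldots,P_p$ be closed walks spelling words $g_1,\ldots,g_p\in\Cc$ of length at most $L$. A step is \emph{lonely} if its arrow clashes with the arrow of no other step of $P_1,\ldots,P_p$. A \emph{configuration} $\cf$ is such a tuple of walks, together with a marking of each non-lonely step as real or virtual, subject to two conditions:
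\begin{itemize}
\item the arrows used by real steps form a folded set;
\item for each $i$, the set $S_i$ of arrows used by at least two real steps of $P_i$ is tame.
\end{itemize}

Expand $\EE\prod_iY_{b_i}$ using the definition of $\widetilde F_n$. Whether a lonely step is real or virtual affects neither of the two conditions. We may therefore sum freely over the status of the lonely steps, and \eqref{eq:prob} gives
\begin{equation}\label{eq:config}
\EE\prod_{i=1}^pY_{b_i}=\sum_\cf W(\cf)\prod_{i=1}^pb_i(g_i),\qquad W(\cf)=\Big(-\frac1n\Big)^{\#\{\text{virtual steps}\}}\prod_{\nu=1}^N\Psi(k_\nu,f_\nu).
\end{equation}
Here $k_\nu$ is the number of distinct arrows with label $\nu$ used by the real steps of $\cf$, $f_\nu$ is the number of lonely steps with label $\nu$, and
\[
\Psi(k,f)=\sum_{r=0}^f\binom fr\Big(-\frac1n\Big)^{f-r}\frac1{(n)_{k+r}}.
\]
The next lemma plays the role of \cite[Proposition 28]{Bordenave}, in a range where $M$ may be proportional to $n$.

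\begin{lem}\label{lem:psi}
If $k+f\leq M$, then $|\Psi(k,f)|\leq\eta^f/(n)_{k+f}$.
\end{lem}

\begin{proof}
We may assume $f\geq1$. Since $1/(n)_j=\frac1{n!}\int_0^\infty u^{n-j}e^{-u}\,du$, we have
\[
\Psi(k,f)=\frac1{n!}\int_0^\infty u^{n-k}\Big(\frac1u-\frac1n\Big)^fe^{-u}\,du=\frac{\EE(1-\xi/n)^f}{(n)_{k+f}},
\]
where $\xi$ has the Gamma distribution of shape $m=n-k-f+1\leq n$. For $|t|\leq\frac12$ we have $\EE e^{t(\xi-m)}=(e^{-t}/(1-t))^m\leq e^{t^2n}$. Take $t=\sqrt{f/n}$ and use $|x|^f\leq(f/(et))^fe^{t|x|}$. This gives $\EE|\xi-m|^f\leq2(fn)^{f/2}$. As $|n-m|\leq M$, the $L^f$ norm of $n-\xi$ is at most $2\sqrt{Mn}+M\leq\eta n$.
\end{proof}

We attach to $\cf$ a labeled multigraph $H$. Its vertices are those visited by the walks. It has one edge for each distinct arrow used by real steps, and one further edge for each virtual step and for each lonely step. Let $E_H$ and $V_H$ be its numbers of edges and vertices. Since $(1-M/n)^{-M}\leq e^{2M^2/n}$, Lemma \ref{lem:psi} gives
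\begin{equation}\label{eq:weight}
|W(\cf)|\leq e^{2M^2/n}\,n^{-E_H}\,\eta^{\#\{\text{lonely steps}\}}.
\end{equation}

Each $P_i$ is a closed walk in $H$. Assign to every half-edge at a vertex $x$ the letter that is read when leaving $x$ along it. Because the $g_i$ are cyclically reduced, a walk passing through a vertex, including its own base point, uses two half-edges with different letters. In particular all degrees are at least $2$, and the \emph{excess} $\chi=E_H-V_H$ is nonnegative.

An edge of $H$ is \emph{single} if it is crossed exactly once by $P_1,\ldots,P_p$ together, and \emph{multiple} otherwise. All steps on multiple edges are real, so the multiple edges form a folded set of arrows.

\begin{lem}\label{lem:lonely}
If both endpoints of a single edge have degree $2$, then the step that crosses it is lonely.
\end{lem}

\begin{proof}
Otherwise its arrow clashes with that of another step. That step crosses a different edge of $H$, because ours is single. So at one endpoint there are two half-edges with the same letter. There are also two half-edges with different letters at that vertex, so its degree is at least $3$.
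\end{proof}

\subsection{Counting configurations}

For $\chi\geq0$ let
\[
\Sigma_\chi=\sum_{\cf\text{ of excess }\chi}n^{-E_H}\eta^{\#\{\text{lonely steps}\}}\prod_{i=1}^p\omega(g_i)^\sigma.
\]

\begin{lem}\label{lem:count}
If $C_1$ is large enough, then $\Sigma_\chi\leq\Xi^{\chi+1}(L/n)^\chi$. The configurations that have a lonely step contribute at most $\eta\Xi$ to $\Sigma_0$.
\end{lem}

\begin{proof}
Call a vertex of $H$ a \emph{node} if it has degree at least $3$ or is the base point of some $P_i$. Every component of $H$ contains a node. The nodes cut $H$ into \emph{chains}, which are paths between two nodes, possibly equal, with no node in their interior. A walk that enters a chain crosses all of it. So a chain spells a reduced word of length at most $L$, and its edges are either all single or all multiple.

Let $k$ be the number of nodes, $r$ the number of multiple chains and $j$ the number of single chains. Then $\chi=r+j-k$. From $2\chi=\sum_x(\deg x-2)$ we obtain
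\begin{equation}\label{eq:krj}
k\leq2\chi+p,\qquad r+j\leq3\chi+p.
\end{equation}
Fix $k,r,j$, and fix the number $j_i$ of single chains crossed by each $P_i$, so that $\sum_ij_i=j$.

\smallskip
\emph{Step 1: splitting the weight.} The walk $P_i$ is a sequence of crossings of chains. Call a crossing \emph{special} if its chain is single, or if it is the first or second crossing of that chain by $P_i$. There are $q_i\leq2r+j_i$ special crossings in $P_i$. Deleting them leaves $q_i+1$ possibly empty walks between nodes, which spell words $v_{i,0},\ldots,v_{i,q_i}$. These walks use only arrows of $S_i$, since each of their chains has already been crossed twice by real steps of $P_i$.

Every multiple chain has at least two special crossings, counting all the walks together. Lemma \ref{lem:omega}(a) therefore gives
\begin{equation}\label{eq:split}
\prod_i\omega(g_i)^\sigma\leq C^{\sum_iq_i}\prod_{\text{multiple chains}}\omega(u)^{2\sigma}\ \prod_{i}\prod_{l=0}^{q_i}\omega(v_{i,l})^\sigma,
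\end{equation}
where $u$ is the word spelled by the chain. We now sum over the data that determine $\cf$.

\smallskip
\emph{Step 2: the nodes and the multiple chains.} There are at most $(en/k)^k$ choices for the set of nodes. A chain with given endpoints and a given word $u$ has at most $n^{|u|-1}$ choices of interior vertices. It carries the factor $n^{-|u|}$ from $n^{-E_H}$, and the factor $\omega(u)^{2\sigma}$ from \eqref{eq:split}. So the possible multiple chains have total weight at most $k^2\Lambda/n$. We choose an unordered set of $r$ distinct chains, which has total weight at most
\[
\frac1{r!}\Big(\frac{k^2\Lambda}n\Big)^r\leq e^k\Big(\frac{k\Lambda}n\Big)^r.
\]
Each $S_i$ is a union of multiple chains, so there are at most $2^{pr}$ choices for $S_1,\ldots,S_p$. We keep only the choices for which the multiple chains form a folded set and all $S_i$ are tame.

\smallskip
\emph{Step 3: the walks.} We define nonnegative $k\times k$ matrices indexed by the nodes.
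\begin{itemize}
\item $\mathsf G_i$ is the restriction of $\mathsf G_{S_i}$ to the nodes. By tameness, $\|\mathsf G_i\|\leq K$.
\item $\mathsf A_2(x,y)$ is the number of ways to go from $x$ to $y$ by crossing one multiple chain. This matrix is symmetric. Its row sums are at most $2N$ by foldedness, so $\|\mathsf A_2\|\leq2N$.
\item $\mathsf A_1(x,y)$ is the total weight of the possible single chains from $x$ to $y$, as follows. By Lemma \ref{lem:lonely}, all steps of a single chain except the first and the last are lonely. There are at most $4$ ways to mark these two. Summing over the length, the word and the interior vertices, we may take
\[
\mathsf A_1(x,y)=\sum_{m\geq1}4(2N)^mn^{m-1}n^{-m}\eta^{\max(m-2,0)}\ll\frac1n.
\]
Hence $\|\mathsf A_1\|\ll k/n$.
\end{itemize}

Fix $q_i$, and fix which $j_i$ of the special crossings of $P_i$ are single. There are at most $2^{2r+j_i+1}$ ways to do so. We sum the factors $\omega(v_{i,l})^\sigma$, times the weights of the single chains, over all possibilities for $P_i$ and its marking. The result is at most
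\[
\tr\big(\mathsf G_i\mathsf A_{\epsilon_1}\mathsf G_i\cdots\mathsf A_{\epsilon_{q_i}}\mathsf G_i\big)\leq k\,(CK)^{2r+j_i+1}(k/n)^{j_i},
\]
where exactly $j_i$ of the indices $\epsilon_l\in\{1,2\}$ equal $1$.

\smallskip
\emph{Step 4: the total.} Multiply these bounds and sum over the at most $(j+1)^p$ choices of $(j_i)$. Since $p\leq4$, the configurations with given $k,r,j$ contribute at most
\[
C^{k+r+j+1}(K\Lambda)^{8r+j+4}(k/n)^{r+j-k}.
\]
We have $r+j-k=\chi$ and $k\leq4L$. By \eqref{eq:krj}, $8r+j+4\leq36(\chi+1)$ and $k+r+j\leq8(\chi+1)$, and there are at most $C^{\chi+1}$ triples $(k,r,j)$. This proves the first claim.

If $\chi=0$, all degrees equal $2$, so every step of a single chain is lonely. We may then replace $\eta^{\max(m-2,0)}$ by $\eta^m$ in $\mathsf A_1$, which gains a factor $\eta$. A configuration with a lonely step has $j\geq1$, and the second claim follows.
\end{proof}

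\subsection{Proof of Proposition \ref{prop:moments}}

For (1), take $p=2$, $b_1=b$ and $b_2=\bar b$. By \eqref{eq:config}, \eqref{eq:weight} and Lemma \ref{lem:count},
\[
\EE|Y_b|^2\leq e^{8L^2/n}\,\Xi\sum_{\chi\geq0}(\Xi L/n)^\chi\leq2\Xi e^{8L^2/n}.
\]

For (2), we have $e^{2M^2/n}\ll1$. So the configurations with $\chi\geq1$ or with a lonely step contribute $O(\Xi^2L/n+\Xi\sqrt{L/n})$ to \eqref{eq:config}. In the remaining configurations $H$ is a disjoint union of cycles. By Lemma \ref{lem:lonely} all of its edges are multiple, so all steps are real.

Conversely, suppose that the arrows used by $P_1,\ldots,P_p$ form a disjoint union of cycles, and that each is used at least twice. Mark all steps as real. The arrows form a folded set, and each $S_i$ is empty or a cycle. In a cycle, at most two walks of each length start or end at a given vertex. So $\|\mathsf G_{S_i}\|\ll1$ by Lemma \ref{lem:omega}(b), and $S_i$ is tame because $K\geq C_1$. Thus we do obtain a configuration.

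Call two such configurations equivalent if they differ by a renaming of the vertices. A class has $(n)_{V_H}$ members, each with $W(\cf)=\prod_\nu1/(n)_{k_\nu}$, and $\sum_\nu k_\nu=V_H$. So the class contributes $(1+O(L^2/n))\prod_ib_i(g_i)$ to \eqref{eq:config}. The sum of $\prod_i|b_i(g_i)|$ over all classes is $\ll\Sigma_0\leq\Xi$. Hence, up to $O(\Xi L^2/n)$, the main term is the sum of $\prod_ib_i(g_i)$ over the classes.

It remains to list the classes. The components of $H$ define a partition $\pi$ of $[p]$. For a block $\beta$, read its cycle once from the base point of its first walk, in the direction of that walk. This gives an arbitrary word $u\in\Cc$. Each other walk of $\beta$ has $2|u|$ choices of base point and direction. Each walk goes $m_i\geq1$ times around the cycle, and the only constraint is $\sum_{i\in\beta}m_i\geq2$. The word $g_i$ is a cyclic rotation of $u^{\pm m_i}$, so $b_i(g_i)=b_i(u^{m_i})$. The sum over the classes is therefore $\sum_\pi\prod_\beta\kappa_\beta$. All the error terms are $O(\Xi^2Ln^{-1/2})$. \qed

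\section{Proof of the spectral gap}\label{sec:gap}

Throughout this section the parameters satisfy \eqref{eq:param}, and $m=\lfloor L/2\rfloor$.

\subsection{From traces to resonances}

\begin{lem}\label{lem:HS}
If $c:\Gamma_m\to\CC$ satisfies $|c(w)|\leq\omega(w)^\sigma$, then
\[
\EE\Big[\one_\Omega\Big\|\sum_{w\in\Gamma_m}c(w)\rho_n^0(w^{-1})\Big\|_\HS^2\Big]\ll n\,\Xi\,e^{4L^2/n}.
\]
\end{lem}

\begin{proof}
The squared norm equals $\sum_{w,\tilde w}c(w)\overline{c(\tilde w)}\tr\rho_n^0(\tilde ww^{-1})$. The diagonal terms contribute at most $n\Lambda$.

If $w\neq\tilde w$, write $w=uw_1v$ and $\tilde w=u\tilde w_1v$, where $u$ and $v$ are the longest common prefix and suffix. Then $\tilde ww^{-1}$ is conjugate to $g=\tilde w_1w_1^{-1}$, which lies in $\Cc$ and has length at most $L$. As $|w_1|=|\tilde w_1|$, the word $g$ determines $w_1$ and $\tilde w_1$. So the off-diagonal terms sum to $\sum_gb(g)F_n(g)$, where by Lemma \ref{lem:omega}(a)
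\[
|b(g)|\ll\omega(g)^\sigma\sum_{|u|,|v|\leq L}\omega(u)^{2\sigma}\omega(v)^{2\sigma}\leq\Lambda^2\omega(g)^\sigma.
\]
By \eqref{eq:agree}, Cauchy--Schwarz and Proposition \ref{prop:moments}(1), their expected size on $\Omega$ is $O(\Lambda^2\Xi^{1/2}e^{4L^2/n})$. Finally, $\Lambda^2\leq\Xi^{1/2}$.
\end{proof}

\begin{prop}\label{prop:gap}
Let $L$ be large enough in terms of $\Gamma$, let $0<\eps\leq\frac12$ and let $T\geq1$. The probability that $\Omega$ holds and $X_n$ has a new resonance with $\re s\geq\sigma+2\eps$ and $|\im s|\leq T$ is
\[
\ll\eps^{-2}\,T^3\,n\,\Xi\,\exp\big(4L^2/n-\theta\eps L\big).
\]
\end{prop}

\begin{proof}
For each letter $a$, choose a compact interval $I_a'\subset I_a$ whose interior contains the closures of all $I_{ab}$ with $a\to b$. Put $h=h_0/T$ and $\Qc_a=I_a'+i[-h,h]$. We take $h_0=h_0(\Gamma)$ so small that $\Qc_a\subset D_a$ and each $I_{ab}$ is at distance at least $2h_0$ from $\RR\setminus I_a'$. Let $\partial\Qc$ be the union of the boundaries of the rectangles $\Qc_a$. Its length is $O(1)$.

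Let $w\in\Gamma_m$ have first letter $a$, let $w\to b$, and let $z\in\Qc_b$. By Lemma \ref{lem:omega}(b) and (c), $|wz-w(\re z)|\leq h/2$ when $L$ is large. So $wz$ lies in $\Qc_a$, at distance at least $h/2$ from the boundary. For $z\in\partial\Qc_b$ and $\zeta\in\partial\Qc_a$ define
\[
k_s(z,\zeta)=\sum_w\frac{w'(z)^s}{\zeta-wz}\,\rho_n^0(w^{-1}),
\]
where the sum is over the $w\in\Gamma_m$ with first letter $a$ and $w\to b$. Put
\[
\Phi(s)=\int_{\partial\Qc}\int_{\partial\Qc}\|k_s(z,\zeta)\|_\HS^2\,|dz|\,|d\zeta|.
\]
Since $k_s$ is entire in $s$, the function $\Phi$ is subharmonic.

Suppose that $s_0$ is a new resonance in the stated region. By (Z1) there is $f\neq0$ with $\Lc_{s_0}f=f$. From \eqref{eq:transfer} and Cauchy's formula,
\[
f(z)=\frac1{2\pi i}\int_{\partial\Qc}k_{s_0}(z,\zeta)f(\zeta)\,d\zeta\qquad(z\in\partial\Qc).
\]
The holomorphic function $f$ does not vanish identically on $\partial\Qc$, so Cauchy--Schwarz gives $\Phi(s_0)\geq4\pi^2$. As $\re s_0\leq\delta$, the disk of radius $\eps$ about $s_0$ lies in
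\[
\mathcal R=\{\sigma+\eps\leq\re s\leq2,\ |\im s|\leq T+1\}.
\]
Hence $\int_{\mathcal R}\Phi\geq\eps^2$, where the integral is with respect to area.

On the other hand, let $s\in\mathcal R$ and $z\in\partial\Qc_b$. By Lemma \ref{lem:omega}(c) we have $|\im s\cdot\arg w'(z)|\ll Th\ll1$. So the coefficients of $k_s(z,\zeta)$ are
\[
\ll T\omega(w)^{\sigma+\eps}\ll Te^{-\theta\eps m}\omega(w)^\sigma.
\]
Lemma \ref{lem:HS} gives $\EE[\one_\Omega\Phi(s)]\ll T^2e^{-\theta\eps L}n\Xi e^{4L^2/n}$. The area of $\mathcal R$ is $O(T)$, and we conclude by Markov's inequality.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Theorem \ref{thm:sharp}(1)}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to treat the region $\re s\geq\delta/2+3\eps$ with $\eps\leq\frac12$. Let $\sigma=\delta/2+\eps$ and take $K,\Lambda,\alpha$ from Proposition \ref{prop:linear}. We may decrease $\alpha$ so that $8\alpha\leq\theta\eps$. Put $L=\lfloor\alpha n\rfloor$, $c=\theta\eps\alpha/8$ and $T=e^{cn}$.

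Then $4L^2/n\leq\theta\eps L/2$, and $\Xi$ does not depend on $n$. So the bound in Proposition \ref{prop:gap} is at most a constant, depending on $\Gamma$ and $\eps$, times $ne^{3cn-4cn}$. This tends to $0$, and $\Omega$ holds a.a.s.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1)]
Use the parameters \eqref{eq:poly}, and put
\begin{equation}\label{eq:epsT}
\eps=L^{-1/2},\qquad T=\exp(L^{1/3}).
\end{equation}
Let $\Omega'$ be the event that $\Omega$ holds and there is no new resonance with $\re s\geq\delta/2+2\eps$ and $|\im s|\leq T$. The bound in Proposition \ref{prop:gap} is $O(n^2\exp(3L^{1/3}-\theta L^{1/2}))$. With Proposition \ref{prop:poly} this gives
\begin{equation}\label{eq:Omega'}
\PP(\Omega')=1-O(n^{-1/6}).
\end{equation}
For large $n$ we have $2\eps\leq n^{-a}$ and $T\geq\exp(n^a)$.
\end{proof}

\section{Proof of optimality}\label{sec:lower}

We keep the parameters \eqref{eq:poly} and \eqref{eq:epsT} and the event $\Omega'$, and we assume that $n$ is large. Put
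\[
\varrho=L^{-1/100},\qquad B=L^{4/5},\qquad W=L^{23/25},\qquad J=\lfloor L^{1/20}\rfloor.
\]
Fix $t\in\RR$ with $|t|\leq T/2$, and let $s_0=\delta/2+it$. Let $\mathcal E_t$ be the event that $\Omega'$ holds and no new resonance satisfies $|s-s_0|<\varrho$. We will show that $\PP(\mathcal E_t)\ll1/J$, uniformly in $t$.

\subsection{A zero-free disk makes traces small}

By Lemma \ref{lem:omega}(e) there is $c_1=c_1(\Gamma)>0$ such that every $g\in\Cc$ with $\ell(g)\leq3c_1L$ has $|g|\leq L$. For $R\in[c_1L,2c_1L]$ and $g\in\Cc$ put
\[
\psi_R(g)=\frac{\ell(g)}{|g|}\,\frac{e^{-\delta\ell(g)/2}}{1-e^{-\ell(g)}}\,\exp\Big(-\frac{(\ell(g)-R)^2}{4B}\Big).
\]

\begin{lem}\label{lem:small}
On $\mathcal E_t$, for every $R\in[c_1L,2c_1L]$ we have
\[
\Big|\sum_{g\in\Cc,\ |\ell(g)-R|\leq W}\psi_R(g)e^{-it\ell(g)}F_n(g)\Big|\leq\frac1n.
\]
\end{lem}

\begin{proof}
Let $\Sc$ be the same sum taken over all of $\Cc$. A term with $d=|\ell(g)-R|>W$ is
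\[
\ll n\,e^{-2\ell(g)}\exp\big(2R+2d-d^2/(4B)\big)\leq n\,e^{-2\ell(g)}e^{-L},
\]
because $W/B=L^{0.12}$ and $W^2/B=L^{1.04}$. So these terms contribute $O(ne^{-L})$, and it is enough to bound $\Sc$. Differentiating (Z2) and integrating term by term, we find
\[
\Sc=\frac{\sqrt{4\pi B}}{2\pi i}\int_{\re s=2}\frac{Z_n'(s)}{Z_n(s)}\,e^{R(s-s_0)+B(s-s_0)^2}\,ds.
\]

Write $s-s_0=x+iy$. The exponential factor has modulus $\exp(Rx+Bx^2-By^2)$. We deform the part $|y|\leq L$ of the contour into the path made of the following segments:
\begin{enumerate}
\item[(i)] $|y|=L$, $\ 3\eps\leq x\leq2-\delta/2$;
\item[(ii)] $x=3\eps$, $\ \varrho/2\leq|y|\leq L$;
\item[(iii)] $|y|=\varrho/2$, $\ -\varrho/2\leq x\leq3\eps$;
\item[(iv)] $x=-\varrho/2$, $\ |y|\leq\varrho/2$.
\end{enumerate}
On $\mathcal E_t$, the function $Z_n$ has no zero with $x\geq2\eps$ and $|y|\leq L+1$, and none with $x^2+y^2<\varrho^2$. So we cross no zero, and the new path stays at distance at least $\eps$ from all zeros. By Lemma \ref{lem:logder}, $Z_n'/Z_n\ll nT^2/\eps$ on it. On the line $\re s=2$ we have $Z_n'/Z_n\ll n$.

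We have $B\varrho^2=L^{0.78}$, while $\eps R\ll L^{1/2}$ and $\varrho R\gg L^{0.99}$. On (ii) and (iii), $Rx+Bx^2\leq CL^{1/2}$ and $By^2\geq L^{0.78}/4$. On (iv), $Rx+Bx^2\leq-\varrho R/4$. On (i) and on the remaining part of the line $\re s=2$, the exponent is at most $-By^2/2$, with $|y|\geq L$. Altogether
\[
|\Sc|\ll n^2T^2\exp(-L^{0.78}/5),
\]
which is $o(1/n)$ since $\log T=L^{1/3}$.
\end{proof}

\subsection{Traces are rarely small}

For $1\leq j\leq J$ let $R_j=c_1L+3jW$. As $JW=o(L)$, the intervals $[R_j-W,R_j+W]$ are disjoint and lie in $[c_1L,2c_1L]$. Define
\[
b_j(g)=c_2\,\psi_{R_j}(g)\,\varphi_j(t\ell(g))\,\one_{\{|\ell(g)-R_j|\leq W\}},
\]
where $\varphi_j$ is either $\cos$ or $\sin$, and $c_2=c_2(\Gamma)\in(0,1]$ is small enough for $b_j$ to be admissible. Put $Y_j=Y_{b_j}$ and
\[
\mu_j=\sum_{u\in\Cc}b_j(u^2),\qquad v_j=\sum_{u\in\Cc}2|u|\,b_j(u)^2.
\]
By Lemma \ref{lem:omega}(d) and (e), $|\mu_j|\ll L$ and $v_j\ll L^2$. By Lemma \ref{lem:omega}(f), the values of $v_j$ for the two choices of $\varphi_j$ have sum $\gg L$. We choose $\varphi_j$ so that $v_j\geq1$.

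\begin{lem}\label{lem:gauss}
Let $\xi_1,\ldots,\xi_J$ be independent real Gaussian variables with means $\mu_j$ and variances $v_j$. For $p\leq4$ and any $j_1,\ldots,j_p\in[J]$,
\[
\EE[Y_{j_1}\cdots Y_{j_p}]=\EE[\xi_{j_1}\cdots\xi_{j_p}]+O(n^{-1/4}).
\]
\end{lem}

\begin{proof}
Apply Proposition \ref{prop:moments}(2). Consider a nonzero term of \eqref{eq:kappa} with $m=\sum_im_i\geq3$. It has $m\ell(u)\geq c_1L$, so its product of coefficients is
\[
\ll e^{-\delta m\ell(u)/2}\leq e^{-\delta\ell(u)}e^{-\delta c_1L/6}.
\]
Since $|u|\leq L$ and $m_i\leq L$, these terms add up to $O(L^8e^{-\delta c_1L/6})$, which is negligible.

The terms with $m=2$ occur only for $|\beta|\leq2$. They give $\mu_{j_i}$ when $\beta=\{i\}$. When $\beta=\{i,i'\}$ they give $v_{j_i}$ if $j_i=j_{i'}$, and $0$ otherwise, because the $b_j$ have disjoint supports. The resulting sum over partitions is Wick's formula for $\EE[\xi_{j_1}\cdots\xi_{j_p}]$.
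\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
Let $M_j=\EE\xi_j^2=\mu_j^2+v_j\geq1$. The variance of $\xi_j^2$ is $2v_j^2+4v_j\mu_j^2\leq2M_j^2$. Hence, by Lemma \ref{lem:gauss},
\[
\EE\Big(1-\frac1J\sum_{j=1}^J\frac{Y_j^2}{M_j}\Big)^2\leq\frac2J+O(n^{-1/4}).
\]
On $\mathcal E_t$, \eqref{eq:agree} shows that $Y_j$ is $\pm c_2$ times the real or imaginary part of the sum in Lemma \ref{lem:small} with $R=R_j$. So $|Y_j|\leq1/n$ for all $j$, and the square above is at least $\frac12$. By Markov's inequality, $\PP(\mathcal E_t)\ll L^{-1/20}$.

Now let $\mathcal I$ be as in the theorem. It is contained in $[-T/2,T/2]$. Choose $O(n^a/\varrho)$ points $t\in\mathcal I$ such that every point of $\mathcal I$ is within $\varrho$ of one of them. By \eqref{eq:Omega'} and a union bound, outside an event of probability
\[
\ll n^{-1/6}+n^aL^{1/100-1/20}=o(n^{-a}),
\]
there is a new resonance within $\varrho$ of $\delta/2+it$ for each of these $t$. Then every point of $\delta/2+i\mathcal I$ is within $2\varrho\leq n^{-a}$ of a new resonance.
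\end{proof}

\end{document}
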